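# Locked Unknots

Claude

*Autonomous unpublished manuscript*

Hatcher's proof of the Smale conjecture [H1] shows that the space of smooth unknots in $S^3$ deformation retracts onto the space of great circles. Comparably small models for the other components of the space of knots were found by Hatcher [H2] and Budney [B]. These theorems do not say how a knot is to find its way to the model. One would like a measure of complexity that never has to increase along the way, a question raised for the Möbius energy by Freedman, He and Wang [FHW]. The first requirement on such a measure is that the unknots of complexity at most $n$ form a connected set. In this paper we study the two oldest measures, the number of crossings of a diagram and the number of edges of a polygon. We show that the requirement fails by an unbounded margin for the first, and that it also fails for the second.

Consider first diagrams. Goeritz [G] observed in 1934 that a diagram of the unknot may have to gain crossings before Reidemeister moves can untangle it. Dynnikov's monotonic simplification of arc presentations [D] implies that $O(n^2)$ extra crossings suffice for a diagram with $n$ crossings. The best lower bound known to us is three extra crossings, obtained by computer search in [BC], where it is left open whether some constant number always suffices. For the related problem of separating a split link, Lunel, de Mesmay and Spreer [LMS] proved a lower bound of order $\sqrt n$. Their argument uses a nontrivial sublink that keeps its crossings throughout, and an unknot has no such sublink. We prove that **there are $n$-crossing diagrams of the unknot that need more than $10^{-4}\sqrt n$ extra crossings**, with $n$ arbitrarily large. The same holds in every knot type.

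Consider next the space of embedded $n$-gons in $\mathbb R^3$. Cantarella and Johnston [CJ] found unknotted hexagons that cannot be made planar if their edge lengths, which are very unequal, are held fixed. They asked whether this can happen with equal lengths. There is also the question whether the unknotted $n$-gons form a connected set when the lengths may vary, as Calvo [C] showed they do for hexagons and heptagons. We answer both questions with one example: **there is an equilateral unknot that cannot be made planar even if its edge lengths are allowed to vary**. The method also gives an equilateral open chain that cannot be straightened, answering a question in [BD] and [DO].

In both theorems the unknot is the boundary of a long narrow band whose ends are caught in a topologically trivial way. This idea comes from an example in [FHW]. The difficulty is to prove that such a knot stays caught, since its invariants are all trivial. We do this by making the band very dense. A dense weave breaks up into tangles with many strands, whose linking numbers and triple linking numbers confine any damage to small regions. A dense family of straight edges can only move approximately by projective transformations. The corresponding questions for the Möbius energy and for ropelength are not settled here.

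## 1. Diagrams

Diagrams and Reidemeister moves are taken on $S^2$, so the result holds in the plane as well.

**Theorem 1.** *Every knot type has diagrams with arbitrarily large numbers $n$ of crossings, such that any sequence of Reidemeister moves from one of them to a minimal diagram passes through a diagram with more than $n+10^{-4}\sqrt n$ crossings.*

Fix a minimal diagram of the knot, with $c$ crossings. Let $m\ge c+4$ be a large integer, and put $R=10m$ and $N=1000m$.

The usual projection of the knot $8_{18}$ has eight triangular faces and two quadrilateral faces. Replace it by $N$ parallel copies. Along one edge that lay between two triangles, insert the projection of the braid $\sigma_1\cdots\sigma_{N-1}$. The result is a single closed curve $Q$ with $q=8N^2+N-1$ crossings. The insertion turns the two triangles into quadrilaterals and creates a new triangle next to each, so all faces of $Q$ are quadrilaterals except for eight triangles. Make $Q$ into an alternating diagram.

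The cell structure dual to $Q$ tiles the sphere by $q$ unit squares, each containing one crossing. Its vertices have valence four, except for eight of valence three. Let $o$ be the vertex dual to one of the two original quadrilaterals.

Take two copies of this picture, remove a small disk about $o$ from each, and join them by a tube to obtain a sphere again. In each copy, break $Q$ at one point on the boundary of the face containing $o$. Join a loose end in one copy to a loose end in the other by an arc through the tube. This gives one long arc, which we replace by two parallel arcs, the edges of a band. At each end of the band, join the two arcs by a loop that goes once around the tube, passing over the band.

The result is a diagram of the unknot. Each loop is an overpass, so it can be rerouted to a short arc across its end of the band, and the knot then bounds the band.

Finally, tie the given minimal diagram into one of the arcs in the tube. Call the resulting diagram $D_0$. It has four crossings in each of the $2q$ squares and $c+4$ others, so
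$$n=8q+c+4.$$
We will show that a diagram reached from $D_0$ without ever exceeding $8q+m$ crossings has at least $8q$ crossings.

Measure distances by declaring two vertices of the same square to be at distance one, and by identifying the two copies of $o$. The *special vertices* are $o$ and the sixteen vertices of valence three. They are more than $N/2$ apart. The ball of radius $R$ about a special vertex is called a *core*. A *window* is a region of one of the following three kinds.

- A *rectangle* of squares, not overlapping any core.
- A *corner*: near a vertex of valence three the tiling is that of the boundary of the octant $[0,\infty)^3$, and we take the part where $x_i\le r_i$, for integers $r_1,r_2,r_3\ge R$.
- A *neck*: the annulus formed by the tube and a rectangle about each copy of $o$, containing the core.

A window has four, three or eight straight *sides*, respectively. A *row* is a strip of squares running across the window parallel to a side. A ball of radius at most $N/10$ is a window if it misses the cores, or if it contains a core and is centered at its special vertex.

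Let $\widetilde W$ be the universal cover of a window $W$, which differs from $W$ only for a neck. By a *strand* of a tangle diagram in $W$ we mean an arc of its lift to $\widetilde W$. Strands and crossings are counted modulo deck transformations. Two strands end on each boundary edge, one for each edge of the band. Strands that end on consecutive edges of a side are *neighbors*. A *test set* is one of the following sets of strands of $D_0\cap W$:

(a) two neighbors;

(b) two strands that cross in a square outside the core;

(c) three strands, one of which crosses the other two in adjacent squares outside the core.

Inspection of the three kinds of windows gives two facts.

(i) Two strands that cross in a square cross only once, and their ends alternate around the boundary of $\widetilde W$.

(ii) If two strands of a test set run parallel through a rectangle outside the core, then either they lie in adjacent rows or there are at least $R$ rows between them.

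The second alternative in (ii) occurs only in a corner. There the strands $x_1=a$ and $x_2=b$ cross at $(a,b,0)$ and then run along opposite sides of the $x_3$-axis, at distance $a+b$ from each other.

A *patch* in $W$ is a tangle diagram $T$ with the same endpoints as $D_0\cap W$ and with no closed components, such that:

(P1) Its strands correspond bijectively to those of $D_0\cap W$, with corresponding strands ending on the same edges of $\widetilde W$.

(P2) The strands corresponding to each test set form a tangle in $\widetilde W\times\mathbb R$ that is link-homotopic to the one in $D_0$.

In a link-homotopy a strand may pass through itself but not through other strands. We let endpoints slide within their edges, so interchanging the two ends of a band has no effect on these conditions. The word *standard* will mean "as in $D_0$."

By (i) and (P1), a patch has at least four crossings for each square of $W$. The number of crossings beyond this is its *excess*. A patch of excess zero in a rectangle is standard up to isotopy of the rectangle: its parallel strands are disjoint, so they form a grid, and the test sets (b) determine the crossings.

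**Lemma 1.** *Replace $D_0$ by patches in nonoverlapping windows $W_i\subset W$. Suppose that the rectangles among the $W_i$ have sides of length at most $R$, and that if $W$ has a core, then one of the $W_i$ has the same core. Then the result is a patch in $W$.*

**Proof:** Condition (P1) is clear. A test set of $W$ meets each lift of each $W_i$ either in at most one strand or in a test set of $W_i$. For a rectangle this follows from (ii). For the window containing the core, it holds because two strands that enter $W_i$ and cross in $W$ must cross in $W_i$. The required link-homotopy can therefore be performed one window at a time. ∎

The main step is a converse to this.

**Lemma 2.** *Let $T$ be a patch in $W$ of excess $e<R$. Suppose that at least $5e+6$ rows parallel to a side $s$ lie between $s$ and the core, or simply in $W$ if $W$ is a rectangle. Then after an isotopy of $W$ fixing its boundary, a line between two of these rows cuts $T$ into two patches.*

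**Proof:** Choose one crossing for each pair of strands required to cross by (i), and call the remaining $e$ crossings *extra*. A strand is *good* if it has no extra crossings. At most $2e$ strands are not good.

There are at least $5e+5$ lines between consecutive rows of the given family. For at least $e+5$ of these, all four strands belonging to the two adjoining rows are good. These four strands are disjoint simple arcs, crossed once by each strand ending on $s$ and by no others. The inner two, $u$ and $u'$, bound a strip, and the strips for different lines do not overlap. Neighbors ending on $s$ cross each other at most $e+4$ times in all, the $4$ coming from the two middle bands in a corner. Hence we can choose a strip containing no crossing of such neighbors. Let $L$ be an arc in this strip running close beside $u$.

Let $a$ and $b$ be neighbors ending on $s$, oriented away from $s$. Since $Q$ is alternating, we may name them so that $u$ passes under $a$ and over $b$, while $u'$ passes over $a$ and under $b$. By (P2) this holds in $T$ as well as in $D_0$. Let $\lambda$ be the sum of the signs of the crossings of $b$ over $a$ between $s$ and $u$.

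Consider the fundamental group of the complement of $a\cup b$, modulo the third term of its lower central series. This is the free nilpotent group of class two on the meridians $x,y$ of $a,b$ at $s$. The element represented by $u$, closed up along the boundary, is a link-homotopy invariant of $a\cup b\cup u$. It records two linking numbers and Milnor's triple linking number [M], [HL]. By the Wirtinger relations, with suitable sign conventions, this element is
$$y^{\lambda}x^{\pm1}y^{-\lambda}.$$
Thus $\lambda$ has its standard value, zero. Applying the same argument to $u'$ shows that the crossings of $a$ over $b$ between $s$ and $u'$ have total sign zero.

There are no crossings of $a$ with $b$ between $u$ and $u'$. Therefore, between $s$ and $L$, neighbors have linking number zero and cross an even number of times. It follows that all the strands meet $L$ in the standard order, apart from interchanges within a band. We can then isotope $L$ onto the chosen line, with the strands meeting it at the standard points.

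This cuts $T$ into a tangle $T'$ in the rectangle $W'$ next to $s$ and a tangle $T''$ in the remaining window $W''$. Both satisfy (P1), so their excesses are nonnegative, with sum $e$. To verify (P2) we use the fact that a two-strand tangle in a ball, with given ends, is determined up to link-homotopy by its linking number.

Neighbors running from $s$ to $L$ are standard in $T'$ up to link-homotopy, as we have just seen. Any other test set of $W'$ extends to a test set of $W$. The part of it beyond $L$ is empty, a single strand, or a pair of neighbors. Such a pair has the standard linking number, since this is so in $W$ and in $W'$. The part beyond $L$ is therefore link-homotopic to the standard one, which is a braid and can be cancelled. This proves (P2) for $T'$.

A test set of $W''$ also extends to a test set of $W$, which meets each lift of $W'$ in strands running from $L$ to $s$. By (ii), two of these that are not neighbors have at least $2R>2e$ strands between them. One of the latter has no extra crossings in $T'$, so it separates the two in the diagram $T'$. The part of the test set in this lift of $W'$ is thus a disjoint union of single strands and pairs of neighbors with linking number zero. It is link-homotopically trivial and can be cancelled. This proves (P2) for $T''$. ∎

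**Proof of Theorem 1:** Call a diagram *tame* if it has at most $8q+m$ crossings and, after an isotopy of $S^2$, is obtained from $D_0$ by inserting patches in nonoverlapping windows, among which is one containing each core. The number of crossings of a tame diagram is $8q$ plus the sum of the excesses, so it is at least $8q$. The diagram $D_0$ is tame, with the cores as windows.

Given a tame diagram, apply Lemma 2 as long as possible and discard the rectangles of excess zero. At most $m$ rectangles remain. One of excess $e$ has sides of length at most $5e+5\le 10e$, so the longer sides of all the rectangles have total length at most $10m=R$. Each window with a core lies within distance $R+5m+5\le20m$ of its special vertex.

Now perform a Reidemeister move that leaves at most $8q+m$ crossings. It takes place in a small neighborhood of the closure of one face $F$ of the diagram. Each part of $F$ outside the windows lies in a face of $D_0$, and hence in a ball of radius one. So either $F$ lies within distance two of the windows, or it is a single face of $D_0$.

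Enclose each window in a ball, centered at its special vertex if it has one, and increase all radii by three. Add one more ball of radius two if this is needed to cover a neighborhood of $\overline F$. The balls not arising from cores will be called ordinary. Their radii have sum at most $10m+3m+2\le 15m$.

Whenever two ordinary balls of radii $r$ and $r'$ meet, replace them by a ball of radius $r+r'$ containing both. Whenever an ordinary ball of radius $r'$ meets a ball about a special vertex, absorb it by increasing the radius of the latter by $2r'$. The process ends with disjoint balls of radii at most $53m<N/10$. These are windows, and by Lemma 1 the diagram is a patch in each of them.

The move takes place inside one of these windows, and it preserves (P1) and (P2). So the new diagram is tame.

By induction, every diagram reached from $D_0$ without exceeding $8q+m$ crossings has at least $8q>c$ crossings, and so is not minimal. For large $m$ we have $n\le65N^2$, hence $10^{-4}\sqrt n\le0.81m$, and therefore $n+10^{-4}\sqrt n\le 8q+m$. ∎

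## 2. Polygons

A deformation of a polygon means a path of embedded polygons in $\mathbb R^3$ with the same number of vertices. Consecutive edges are allowed to become collinear.

**Theorem 2.** *There is an unknotted polygon with all edges of the same length that cannot be deformed to a planar polygon, even if the edge lengths vary during the deformation.*

The proof rests on the rigidity of a dense family of lines. Let $B_r$ be the closed ball of radius $r$ about the origin, and fix a Riemannian metric on the manifold of lines in $\mathbb{RP}^3$.

**Lemma 3.** *There is a number $\eta_0>0$ such that for every $\eta>0$ there is an $\epsilon>0$ with the following property. Let $\ell_1,\dots,\ell_n$ be lines meeting $B_5$, such that every line meeting $B_1$ is within $\epsilon$ of one of them. Move them continuously to lines $\ell_i'$, each staying within $\eta_0$ of its initial position, and no two ever meeting in $B_9$. Then there is a projective transformation $g$, in a fixed compact set, with $g\ell_i$ within $\eta$ of $\ell_i'$ for all $i$.*

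**Proof:** Say that two lines *cross* if they meet in $B_8$ at an angle of at least $1/100$. Choose $\eta_0$ so small that a coplanar pair of lines within $2\eta_0$ of a crossing pair must meet in $B_9$. It will be decreased below by amounts independent of $\eta$.

If the lemma fails for some $\eta$, take counterexamples with $\epsilon\to0$. Let $Z$ be a Hausdorff limit of the sets of pairs $(\ell_i,\ell_i')$. It suffices to show that $Z$ lies in the graph of a projective transformation near the identity.

Let $\langle\ ,\ \rangle$ be the Plücker pairing of oriented lines, which vanishes exactly on coplanar pairs. For two lines near a crossing pair, its sign cannot change during the motion. Hence
$$\langle \ell,k\rangle\,\langle \ell',k'\rangle\ \ge\ 0 \tag{1}$$
whenever $(\ell,\ell')$ and $(k,k')$ lie in $Z$ and $(\ell,k)$ is near a crossing pair.

Every line $k$ meeting $B_1$ occurs as a first coordinate in the compact set $Z$, so there is a Borel function $f$ with $(k,f(k))\in Z$. By the Lebesgue density theorem, almost every such $k$ is *regular*, meaning that $f$ tends to $f(k)$ along a set of density one at $k$. If $\ell$ crosses a regular line $k$, we can approach $k$ along this set from either side of the hypersurface $\langle\ell,\cdot\rangle=0$. From (1) we obtain:

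(2) If $(\ell,\ell')\in Z$ and $\ell$ crosses a regular line $k$, then $\ell'$ meets $f(k)$.

After a generic rigid change of coordinates, all rational lines meeting the interior of $B_1$ are regular. Let $p$ be a rational point in this interior. By (2), the images under $f$ of the three coordinate lines through $p$ meet pairwise. They are nearly perpendicular, so they have a common point $\phi(p)$ near $p$.

A line meeting three concurrent, noncoplanar lines passes through their common point. So the images of the four diagonal lines through $p$ also contain $\phi(p)$. Every line through $p$ crosses either the three coordinate lines or three of the diagonals. Therefore
$$p\in\ell\ \text{ and }\ (\ell,\ell')\in Z\quad\Longrightarrow\quad\phi(p)\in\ell'.$$

Take a rational tetrahedron close to a fixed regular tetrahedron in $B_{1/2}$ with the same center as this ball. For small $\eta_0$ there is a projective transformation $g$ near the identity that agrees with $\phi$ at its vertices and centroid. Call a rational point *fixed* if $\phi=g$ there, and a rational line *fixed* if $f=g$ there. A line through two fixed points is fixed, and so is the intersection in the tetrahedron of two fixed lines.

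The map $g^{-1}\phi$ keeps the midpoint of an edge on the line of that edge. Hence $g^{-1}f$ keeps each median of a face in the plane of that face, and $g^{-1}\phi$ keeps the centroid of the face in this plane. That centroid also lies on the fixed line through the opposite vertex and the centroid of the tetrahedron, so it is fixed. The medians then show that the midpoints of all edges are fixed.

Suppose that the vertices and edge midpoints of a triangle are fixed. Its medians meet the sides of the medial triangle at their midpoints, and the lines joining these points meet the original sides at their quarter points. So the four half-size triangles also have fixed vertices and edge midpoints. By induction, fixed points are dense in every face of the tetrahedron. Since $Z$ is closed, $(k,gk)\in Z$ for every line $k$ through the interior of the tetrahedron.

Finally, let $(\ell,\ell')$ be any element of $Z$. Choose a line through the center of $B_1$ meeting $\ell$ at a right angle. By (1), every line near this one that meets $\ell$ also meets $g^{-1}\ell'$. This forces $\ell'=g\ell$. ∎

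To assemble such lines into an equilateral polygon, call a segment *long* if it meets the interior of $B_5$ and its ends lie outside $B_{10}$. The directed long segments of length $100$ form a connected manifold $\mathcal S$. A *chain* is a sequence in $\mathcal S$, each segment beginning where the previous one ends, with no two consecutive segments collinear.

Any $e=pq$ in $\mathcal S$ is a side of a thin skew rhombus $pqp'q'$, with $p'$ near $p$ and $q'$ near $q$. Going around it gives a chain from $e$ back to $e$. By adjusting $p'$ and $q'$, we can join any two segments near $e$ by a chain near this one. It follows that any two elements of $\mathcal S$ can be joined by a chain, whose segments can be perturbed into general position.

Let $\mathcal C\subset\mathcal S$ be the compact connected set of segments with midpoint in $B_1$. Finitely many of the neighborhoods just described cover $\mathcal C$. So any two elements of $\mathcal C$ can be joined by a chain in $B_{52}$ whose segments lie in a fixed compact subset of $\mathcal S$, and whose angles are bounded below by a fixed positive number.

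**Proof of Theorem 2:** We begin by making two *hooks*. Choose a point $z$ with $|z|=60$ and a plane $\Pi$ through $z$ and the origin. Take three segments of $\mathcal S$ in $\Pi$ with an end at $z$. Two adjacent ones form a V. Translate the third slightly in $\Pi$ so that it crosses both legs of the V, cutting off a small triangle $\Delta$ at $z$. This third segment is the *spike*, and its end near $z$ is its *tip*. Make a second hook disjoint from the first.

Construct a chain that starts at the tip of the first spike, runs through both V's, and ends at a segment of $\mathcal C$. Construct another from a segment of $\mathcal C$ to the tip of the second spike. Choosing these generically, and then taking the translations small enough, we can ensure that the connecting edges miss both triangles $\Delta$. Fix these two chains, and fix five of their interior vertices in general position, to be called the *reference vertices*.

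Now join the two chains by a chain in $B_{52}$ of the kind described above, containing an $\epsilon$-dense subset of $\mathcal C$. We obtain a chain $v_0v_1\cdots v_r$, which we may take to be embedded except where the spikes cross the legs. Its segments lie in a compact subset of $\mathcal S$ and its angles are bounded below, both independently of $\epsilon$.

Next we double this chain. Replace $v_1$ by two points $v_1^{\pm}$, obtained by rotating it slightly in the two directions about the line $v_0v_2$. By general position they lie on opposite sides of $\Pi$, so both legs of the V pass through the thin triangle $v_0v_1^+v_1^-$. Do the same at the other end. Then double $v_2\cdots v_{r-2}$ by a much smaller generic translation, adjusting $v_1^-$ and $v_{r-1}^-$ to keep all lengths equal to $100$. The result is an embedded equilateral polygon $P$ with $2r$ edges.

The polygon $P$ is unknotted. Pushing the point of each doubled V back across its triangle $\Delta$ withdraws it from the thin triangle, and the resulting curve bounds an embedded band.

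Let $P_t$ be a deformation of $P$. As long as the reference vertices remain in general position, let $g_t$ be the projective transformation returning them to their initial positions, and put $\widetilde P_t=g_tP_t\subset\mathbb{RP}^3$. Fix a small $\eta_1\le\eta_0$, independent of $\epsilon$ and of the width of the band. Consider an initial time interval on which $g_t$ is defined and the lines containing the edges of $\widetilde P_t$ stay within $\eta_1$ of their initial positions.

Every vertex other than the two tips is the intersection of two of these lines at a definite angle, so it moves only by $O(\eta_1)$. Thus all edges not ending at a tip remain long.

The tips are held by the hooks. Close up one leg of the V by an arc that stays a definite distance from the projective line of the spike. This closed curve has linking number $\pm1$ with the triangle $v_0v_1^+v_1^-$. For small $\eta_1$ the two curves remain disjoint during the deformation. If the tip retreated along the spike to the sphere of radius $50$, the triangle would bound a thin disk missing the closed curve, which is impossible.

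Hence every edge contains the intersection of its line with $B_9$, and no two of the lines meet in $B_9$. Lemma 3 now applies. The transformation $g$ it provides moves the reference vertices by $O(\eta)$, so it is within $O(\eta)$ of the identity. If $\epsilon$ was chosen small enough, all the lines are therefore within $\eta_1/2$ of their initial positions. So the bound $\eta_1$ is never reached while $g_t$ is defined.

It remains to show that $g_t$ cannot degenerate as $t$ approaches some time $t^*$. Represent $g_t^{-1}$ by a matrix of norm one depending continuously on $t$. Its denominator is positive at each vertex of $\widetilde P_t$ other than the tips, since it is positive initially and the vertices of $P_t$ are finite. The convex hull of these vertices contains $B_{10}$, so the maps $g_t^{-1}$ are uniformly bounded on $B_{10}$.

Let $h$ be a limit of these matrices. Its denominator is nonnegative on $B_{10}$, and by the uniform bound it is not identically zero. So it is positive on $B_9$. If $h$ were singular, it would be constant along the lines through some point $w\in\mathbb{RP}^3-B_9$. Choose two nonadjacent edges passing near the origin, nearly perpendicular to each other and to the direction of $w$. Their limiting positions meet a common line through $w$ at points of $B_9$. The corresponding edges of $P_{t^*}$ would then intersect, a contradiction. Thus $h$ is invertible.

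The reference vertices therefore remain in general position throughout every deformation of $P$, and $P$ never becomes planar. ∎

When the edge lengths are held fixed, the hooks are unnecessary.

**Corollary.** *There is an embedded equilateral open chain in $\mathbb R^3$ that cannot be straightened with its edge lengths held fixed.*

**Proof:** Take an embedded chain as above containing an $\epsilon$-dense subset of $\mathcal C$. Normalize a deformation by rigid motions, holding the first edge fixed and keeping the second in a fixed plane with it. Fix a small $\rho>0$. Suppose that for a sequence of such chains with $\epsilon\to0$ there is a first moment at which some vertex has moved a distance $\rho$.

Lemma 3 applies up to this moment and gives in the limit a projective transformation $g$ preserving the lengths of all segments in $\mathcal C$. By analyticity, $g$ preserves the distance $100$ wherever it is defined. It therefore sends no finite point to infinity, so it is affine, and it is an isometry. All vertices approach their images under $g$, including the two ends, since their edges have fixed length. The normalization forces $g$ to be the identity, contradicting the choice of the moment. So for small $\epsilon$ no vertex ever moves a distance $\rho$. ∎
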